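# Achieving Capacity with Convolutional Codes of Large Free Distance

Claude

*Autonomous unpublished manuscript*

**Abstract.** Coding theorems for convolutional codes average over random ensembles, whereas the codes in use are fixed, time-invariant, and selected for their free distance. We prove that at rate $1/2$, and more generally at rate $(n-1)/n$, this selection suffices. A sequence of such codes achieves capacity on all binary memoryless symmetric channels, under bitwise maximum a posteriori (MAP) decoding, if and only if its free distance tends to infinity. At rate $1/n$ the same holds with the dual free distance. At every rate $k/n$ we give a sufficient distance condition and explicit codes that meet it. The proof rests on one-step prediction of the syndrome and on its decision-feedback dual. The same codes achieve the rate-distortion function of the binary symmetric source.

## I. Introduction

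The information rate of a convolutional code over a noisy channel is a limit of mutual informations between long vectors. Its free distance, on the other hand, only describes its behavior when the noise is weak. For Gaussian processes, prediction reduces limits of this kind to one-step quantities. Zamir, Kochman and Erez [1] showed that the rate-distortion function is a scalar mutual information inside a prediction loop, and that this form is dual to the decision-feedback form of channel capacity [2].

We apply an analogous reduction, in both of its forms, to the *syndrome* of a convolutional code. It reveals that the free distance controls the performance all the way up to the Shannon limit.

### Convolutional Codes and Capacity

Elias [3] showed that randomly chosen convolutional codes achieve the capacity of the binary symmetric channel (BSC). Error exponents were later obtained for random time-varying codes [4] and for random time-invariant codes [5]. These theorems do not identify a good code. In practice one takes a code of maximal free distance for the available memory [6], [7]. Two questions result. Do these codes approach capacity as their memory grows? And can one write down, without searching through an ensemble, capacity-achieving time-invariant codes with a fixed number of input and output streams? To our knowledge both questions have been open.

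For block codes, deterministic solutions include polar codes [8] and Reed–Muller codes [9]–[11]. Spatially coupled codes [12] also approach capacity, but they are random and their number of streams grows. A large minimum distance gives a block code a sharp decoding threshold [13], which may however lie well below capacity. Whether growing distance and dual distance suffice for transitive block codes on the erasure channel was asked in connection with [9]. We do not decide that question. We prove a convolutional counterpart of it, for all symmetric channels, and answer both questions above affirmatively.

### Syndromes and Prediction

Consider a rate-$1/2$ code. At each time two noise bits enter and one syndrome bit leaves. The entropy rate of the syndrome is the entropy of one syndrome bit given its past. It is at most one bit, and at most the entropy of two noise bits. Achieving capacity amounts to meeting the smaller of these bounds.

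Suppose that neither bound is met, and switch the noise on only at a small set of times. If the free distance is large, the syndrome determines this noise, so all of its entropy must show up in prediction errors. There is too much of it to fit near the noisy times. It follows that there are many *disjoint* sets of times, each of which disturbs the prediction of one and the same syndrome bit. Their disturbances add up independently and make that bit almost uniform, which is a contradiction.

The reduction to one-step quantities uses the chain rule and resembles that of [1]. The dichotomy just described, and the induction which extends it to several parity checks, are modeled on Hochman's work on self-similar measures [14], [15]. Indeed, the syndrome of i.i.d. noise is a self-similar random Laurent series. Hochman's dimension formulas are over the reals and assume exponential separation. Here a count of leading terms replaces that assumption, and the use of multi-dimensional progressions makes the bound depend on Hamming weights alone.

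Sections II and III state and prove the main result. Section IV examines the distance parameter that appears in it and gives the converse. Section V treats explicit codes and block error probability, and Section VI treats source coding.

## II. Main Result

Let $O=\mathbb F_2[[z]]$ and $K=\mathbb F_2((z))$ be the power series and the Laurent series in the delay $z$. For $0<k<n$, an $(n,k)$ *convolutional code* is a $k$-dimensional subspace $V\subset K^n$ with a basis of polynomial vectors [16]. Put
$$R=k/n,\qquad s=n-k .$$
The code is the kernel of an $s\times n$ polynomial parity-check matrix $M$, whose degree we denote by $\nu$. The *terminated code* $V_L$ consists of the polynomial words of $V$ of degree less than $L$. It is a binary linear code of length $nL$, and
$$\dim V_L\ge nL-s(L+\nu)=kL-s\nu . \tag{1}$$

The weight of a vector in $K^n$ is its number of nonzero binary coefficients. The free distance $d_{\rm free}$ is the least weight of a nonzero word of $V$. The dual free distance $d^\perp$ is the least weight of a nonzero vector orthogonal to $V$. To treat all rates together we define the *stability distance* $d^*$. It is the least $d$ for which some subspace $U\subset K^n$, spanned by vectors of weight at most $d$, satisfies
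$$\dim(V\cap U)>R\,\dim U. \tag{2}$$
Section IV shows that $d^*=d_{\rm free}$ when $k=n-1$, and in particular when $(n,k)=(2,1)$.

A binary memoryless symmetric (BMS) channel is equivalent to a BSC whose crossover probability is drawn independently at each use and revealed to the receiver [17]. The class includes the erasure channel and the binary-input Gaussian channel. Let $C$ be the capacity in bits. A word $X$, uniform on $V_L$, is sent, and $Y$ is received. Let $P_b$ be the error probability of bitwise MAP decoding, averaged over the $nL$ code bits.

**Theorem 1 (Distance implies capacity).** *For every $n$ there is a constant $c_n$ with the following property. Let $V$ be an $(n,k)$ convolutional code with $d^*\ge2$, and put*
$$\varepsilon=c_n(\ln d^*)^{-1/5}.$$
*Then for every BMS channel and every $L$,*
$$\frac{1}{nL}H(X|Y)\le \max\{R-C,0\}+\varepsilon . \tag{3}$$
*If $C>R$, then*
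$$P_b\le\frac{\varepsilon}{2(C-R)} . \tag{4}$$

By (1) and (3), the information rate of a long transmission is within $\varepsilon$ of $\min\{R,C\}$. The bound involves neither the memory nor any other feature of the generators. With a systematic encoder the message bits are among the code bits, so (4) controls their error rate too.

Say that a sequence of $(n,k)$ codes *achieves capacity* if, on every BMS channel with $C>R$, the quantity $\limsup_{L\to\infty}P_b$ tends to zero along the sequence.

**Theorem 2 (Characterization at rates $(n-1)/n$ and $1/n$).** *A sequence of $(n,n-1)$ codes achieves capacity if and only if $d_{\rm free}\to\infty$. A sequence of $(n,1)$ codes achieves capacity if and only if $d^\perp\to\infty$.*

Theorem 1 is proved in the next section, and Theorem 2 in Section IV. Both concern optimal decoding, whose trellis complexity is exponential in the memory.

## III. Proof of Main Result

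In this section $V$ may be any subspace of $K^n$, and $M$ any $s\times n$ matrix over $K$ of rank $s$ with kernel $V$. Let $E_j\in\mathbb F_2^n$, $j\in\mathbb Z$, be the noise at time $j$. Entropies and MAP estimates of noise and syndromes are always conditioned on the crossover probabilities. Each noise bit then has entropy
$$\theta=1-C .$$
For a finite set $B\subset\mathbb Z$, the syndrome of the noise on $B$ is
$$S^B=M\sum_{j\in B}E_jz^j=\sum_m S^B_mz^m,\qquad S^B_m\in\mathbb F_2^s .$$

We shall need to vary what counts as the past of a syndrome. A *lattice* is a set $\Lambda=AO^s$ with $A$ an invertible matrix over $K$. Knowing $S^B$ modulo $O^s$ means knowing its digits before time $0$. Other lattices correspond to other choices of $M$. For lattices $\Lambda\subset\Lambda'$ put
$$H_B(\Lambda|\Lambda')=H(S^B\bmod\Lambda\mid S^B\bmod\Lambda'),\qquad \bar H(\Lambda|\Lambda')=\sup_BH_B(\Lambda|\Lambda').$$
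These are at most the binary dimension $\dim(\Lambda'/\Lambda)$.

If $B\subset B'$, conditioning on the noise in $B'\setminus B$ turns $H_{B'}$ into $H_B$. Hence $H_B$ increases with $B$, and the supremum is a limit as $B$ exhausts $\mathbb Z$. The chain rule and stationarity give, for $\Lambda\subset\Lambda'\subset\Lambda''$,
$$\bar H(\Lambda|\Lambda'')=\bar H(\Lambda|\Lambda')+\bar H(\Lambda'|\Lambda''),\qquad \bar H(z\Lambda|z\Lambda')=\bar H(\Lambda|\Lambda'). \tag{5}$$

Define the *innovation entropy*
$$\Phi(V)=\bar H(z\Lambda|\Lambda). \tag{6}$$
If $\Lambda\subset\Lambda'$, splitting $\bar H(z\Lambda|\Lambda')$ once at $\Lambda$ and once at $z\Lambda'$ shows that both lattices give the same value in (6). Any two lattices lie in a third, so $\Phi(V)$ depends on neither $\Lambda$ nor $M$. Taking $\Lambda=O^s$,
$$\Phi(V)=\sup_B H(S_0^B\mid S^B_{<0}). \tag{7}$$

The first lemma gives the decision-feedback form of this quantity.

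**Lemma 1.** *Scale $M$ so that its entries lie in $O$, and let $S=M\sum_{j\ge0}E_jz^j$. Then*
$$I(E_0;S_0,\dots,S_m)=H(S_m|S_0,\dots,S_{m-1})\ \uparrow\ \Phi(V)\quad\text{as } m\to\infty. \tag{8}$$
*Consequently, for every finite $B$,*
$$H(S^B)\ge |B|\,\Phi(V). \tag{9}$$
*If $M$ is polynomial, then $H(S^{[0,L)})/L\to\Phi(V)$.*

*Proof.* The series $S-ME_0$ is independent of $E_0$ and distributed as $zS$. Thus
$$H(S_0,\dots,S_m|E_0)=H(S_0,\dots,S_{m-1}),$$
which is the equality in (8). The conditional entropy in (8) is the term of (7) with $B=[-m,0]$. Noise at positive times does not affect the terms of (7), so the convergence follows.

By the chain rule and the independence of the noise,
$$H(S^B)=\sum_{j\in B}I\big(E_j;S^{B\cap[j,\infty)}\big).$$
Adding the independent noise at the remaining times after $j$ cannot increase the $j$-th term. By (8) this term is therefore at least $\Phi(V)$, and (9) follows.

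Finally, if $M$ has degree $\nu$, then $H(S^{[0,L)})\le H(S_0,\dots,S_{L-1})+s\nu$. Together with (8) and (9), this gives the last claim. ∎

The next lemma is the core of the argument. If (9) is loose for all small sets, then some direction of the syndrome is almost unpredictable, whatever lattice defines the past.

**Lemma 2.** *For every $n$ there is a constant $b_n$ such that for each $0<\eta\le1/2$ there is an integer $N\le\exp(b_n\eta^{-5})$, depending only on $n$ and $\eta$, with the following property. If*
$$H(S^B)\ge(\Phi(V)+\eta)|B|\qquad\text{whenever }1\le|B|\le N, \tag{10}$$
*then every lattice $\Lambda$ lies in a lattice $\Lambda'$ with*
$$\dim(\Lambda'/\Lambda)=1,\qquad \bar H(\Lambda|\Lambda')\ge1-\eta . \tag{11}$$

*Proof.* Set
$$p=\frac{\eta^2}{4n^2(n+2)^2},\quad J=\Big\lceil \frac{2^n}{p}\ln\frac1\eta\Big\rceil,\quad \ell=\Big\lceil\Big(\frac{8nJ^2}{\eta}\Big)^2\Big\rceil,\quad N=(3\ell^J)^J .$$
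Then $\ln N\le2J^2\ln\ell\le b_n\eta^{-5}$. Since $(\ln\ell)/\ell\le\ell^{-1/2}$, we also have
$$N^{1/\ell}\le e^{\eta/(4n)}\le1+\frac{\eta}{2n}. \tag{12}$$
Change basis so that $\Lambda=zO^s$, and write $\varphi(B)=H(S^B_0|S^B_{<0})$. By (7), $\varphi(B)\le\Phi(V)\le n$.

*Step 1: one new disturbing set.* Let $F$ and $B$ be finite sets with $1\le|B|\le N$, whose difference set $B-F=\{b-f: b\in B,\ f\in F\}$ satisfies
$$|B-F|\le\Big(1+\frac{\eta}{2n}\Big)|B| . \tag{13}$$
We claim that some translate $B-m$ is disjoint from $F$ and has $\varphi(B-m)\ge\eta/(2n)$.

By the chain rule and stationarity,
$$H(S^B)=\sum_{m\in\mathbb Z}H(S_m^B|S^B_{<m})=\sum_{m\in\mathbb Z}\varphi(B-m). \tag{14}$$
The values of $S^B$ lie in a binary vector space of dimension at most $n|B|$. If the $m$-th term of (14) is positive, two of these values first differ at time $m$, so the space contains a vector whose first nonzero digit is at time $m$. Vectors that start at different times are linearly independent. Hence (14) has at most $n|B|$ nonzero terms.

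The translate $B-m$ meets $F$ exactly when $m\in B-F$. By (13), these $m$ contribute at most $(\Phi(V)+\eta/2)|B|$ to (14). By (10), the other $m$ contribute at least $\eta|B|/2$. One of them contributes at least $\eta/(2n)$, as claimed.

*Step 2: many disjoint disturbing sets.* We construct disjoint sets $B_1,\dots,B_J$ with $\varphi(B_i)\ge\eta/(2n)$, together with integers $m_1,\dots,m_J$. Write
$$Q_i(r)=\{a_1m_1+\dots+a_im_i:\ a_t\in\mathbb Z,\ |a_t|\le r\},\qquad Q_0(r)=\{0\}.$$
We maintain the property that $F_i=B_1\cup\dots\cup B_i$ lies in $Q_i(\ell^i)$, starting from $F_0=\emptyset$.

Let $i<J$. The nested sets $Q_i(j\ell^i)$, $0\le j\le\ell$, have sizes between $1$ and $N$. So for some $j<\ell$,
$$|Q_i((j+1)\ell^i)|\le N^{1/\ell}\,|Q_i(j\ell^i)| .$$
Take $B=Q_i(j\ell^i)$. Then $B-F_i\subset Q_i((j+1)\ell^i)$, and (12) gives (13). Step 1 supplies $m_{i+1}$ and $B_{i+1}=B-m_{i+1}$. This set lies in $Q_{i+1}(\ell^{i+1})$, so the construction continues.

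*Step 3: adding the disturbances.* Let $p_i$ be the MAP error probability for $S_0^{B_i}$ given $S^{B_i}_{<0}$. With $h$ the binary entropy function, Fano's inequality gives
$$\frac{\eta}{2n}\le h(p_i)+sp_i\le(n+2)\sqrt{p_i},$$
so $p_i\ge p$.

For nonzero $v\in\mathbb F_2^s$, let $e_{i,v}$ be the same error probability when $S_0^{B_i}\bmod v$ is also given. If a posterior law $\pi$ of $S_0^{B_i}$ has mode $x$, the pair $\{x,x+v\}$ contributes $\pi(x+v)$ to this error. Summing over $v$ and averaging gives $\sum_ve_{i,v}\ge p_i$. We can therefore fix $v$ with
$$\sum_i e_{i,v}\ge Jp/2^n .$$

Choose a linear functional $\lambda$ with $\lambda(v)=1$. Reveal $S^{B_i}_{<0}$ and $S_0^{B_i}\bmod v$ separately for every $i$. The sets $B_i$ are disjoint, so the bits $\lambda(S_0^{B_i})$ and their respective observations are independent across $i$. Posterior biases multiply under addition. Hence the MAP error probability $e$ for the sum $\lambda(S_0^{F_J})$ satisfies
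$$1-2e=\prod_{i=1}^J(1-2e_{i,v})\le \exp(-2Jp/2^n)\le\eta .$$
The conditional entropy of a bit is at least twice its MAP error probability, so here it is at least $1-\eta$. The revealed data determine $S^{F_J}$ modulo the lattice $\Lambda'=zO^s+Ov$. Thus $H_{F_J}(\Lambda|\Lambda')\ge1-\eta$. ∎

When $s=1$, (11) says that $\Phi(V)\ge1-\eta$. For larger $s$ the direction $v$ depends on the lattice, and we must extract a single direction that can be removed.

**Lemma 3.** *Suppose that $s\ge1$ and that every lattice has an extension as in (11). Then there is a subspace $V'\supset V$ with $\dim V'=\dim V+1$ and*
$$\Phi(V)\ge\Phi(V')+1-2s\eta .$$

*Proof.* Call $\dim(\Lambda'/\Lambda)-\bar H(\Lambda|\Lambda')$ the *defect* of the extension $\Lambda\subset\Lambda'$. Defects are nonnegative, and by (5) they add along chains.

Fix a positive integer $a$. Applying (11) $2sa$ times, starting from $O^s$, gives an extension of dimension $2sa$ and defect at most $2sa\eta$. By the Smith normal form over $O$, the extended lattice is $\bigoplus_t z^{-a_t}Ou_t$, where $u_1,\dots,u_s$ is a basis of $O^s$ and $\sum_ta_t=2sa$. Some $a_t$ is at least $2a$. Let $w_a$ be the corresponding basis vector, so that $w_a\in O^s\setminus zO^s$. The extended lattice contains
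$$\Lambda_i=O^s+z^{-i}Ow_a\qquad\text{for } 0\le i\le 2a .$$
Therefore, for some $i$ with $a\le i<2a$, the step $\Lambda_i\subset\Lambda_{i+1}$ has defect at most $2s\eta$. Apply (5) to the chain $z\Lambda_i\subset z\Lambda_{i+1}\subset\Lambda_i$. For every finite $B$ we obtain
$$\Phi(V)\ge1-2s\eta+H_B\big(zO^s+z^{-i}Ow_a\ \big|\ O^s+z^{-i}Ow_a\big). \tag{15}$$

Let $a\to\infty$ along a subsequence on which $w_a$ converges digit by digit to some $w\in O^s\setminus zO^s$. Fix $B$, and choose $r\ge0$ such that all values of $S^B$ lie in $z^{-r}O^s$. Eventually $i\ge r$ and $w_a\equiv w \pmod{z^{r+1}}$. Then, for $b=0,1$,
$$(z^bO^s+z^{-i}Ow_a)\cap z^{-r}O^s=z^bO^s+z^{-r}Ow=(z^bO^s+Kw)\cap z^{-r}O^s .$$
So the last term of (15) equals
$$H\big(S^B\bmod (zO^s+Kw)\ \big|\ S^B\bmod (O^s+Kw)\big).$$
This is the term of (7) for the subspace $V'=M^{-1}(Kw)$, whose syndromes lie in $K^s/Kw$. Taking the supremum over $B$ proves the lemma. ∎

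*Proof of Theorem 1.* Fix $\eta$, and let $N$ be as in Lemma 2. As long as the current subspace satisfies (10), enlarge it by Lemmas 2 and 3. Condition (10) fails for $K^n$, so we stop after at most $n$ steps. We then have a subspace $V'\supset V$, with syndrome $S'$, and a set $B$ with $1\le|B|\le N$, such that
$$\Phi(V)\ge\dim V'-k+\frac{H(S'^B)}{|B|}-3n^2\eta . \tag{16}$$

Assume that $nN<d^*$. Let $U$ be the span of the words of $V'$ of weight at most $nN$, and put $u=\dim U$. Since (2) fails for $U$,
$$\dim V'-k\ge u-\dim(V\cap U)\ge(1-R)u . \tag{17}$$

Choose $u$ of the $n$ coordinates onto which $U$ projects injectively. Two noise patterns on $B$ with the same syndrome $S'^B$ differ by a word of $U$. If they also agree in the chosen coordinates, they are equal. Hence $n\theta|B|\le H(S'^B)+u\theta|B|$. Inserting this and (17) into (16) gives
$$\Phi(V)\ge(1-R)u+\theta(n-u)-3n^2\eta\ \ge\ n\min\{1-R,\theta\}-3n^2\eta . \tag{18}$$

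For large $d^*$ take $\eta=(2b_n/\ln d^*)^{1/5}$. Then $N\le\sqrt{d^*}$, so indeed $nN<d^*$. This proves
$$\Phi(V)\ge n\min\{1-R,\theta\}-n\varepsilon . \tag{19}$$
For the remaining values of $d^*$, enlarge $c_n$ so that $\varepsilon\ge1$, which makes (19) trivial.

Given $Y$, the noise has its prior law conditioned on its syndrome. By (9),
$$H(X|Y)=nL\theta-H(S^{[0,L)})\le L\,(n\theta-\Phi(V)). \tag{20}$$
Now (3) follows from (19).

For (4) we use an erasure argument in the spirit of the area theorem [9], [17]. Erase each output independently with probability $\alpha=1-R/C$. The result is a BMS channel of capacity $R$, so by (3) its equivocation is at most $nL\varepsilon$.

Index the code bits by $t$, and let $Y_{\sim t}$ be all outputs of the original channel except $Y_t$. For $t\notin A$, the quantity
$$I(X_t;Y_t|Y_A)=I(X_t;Y_t)-I(Y_A;Y_t)$$
decreases as $A$ grows. Revealing the erased outputs one at a time therefore gives
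$$nL\varepsilon\ge\alpha\sum_tI(X_t;Y_t|Y_{\sim t}).$$
By concavity, an input law $(q,1-q)$ yields mutual information at least $2C\min\{q,1-q\}$. Each term of the sum is thus at least $2C$ times the MAP error probability of $X_t$ given $Y_{\sim t}$, and this probability is no smaller than the one given $Y$. Hence $\varepsilon\ge2\alpha CP_b$, which is (4). ∎

## IV. Properties of the Stability Distance

The first two observations below, together with Theorem 1, prove Theorem 2.

**The extreme rates.** Let $k=n-1$. If $U\not\subset V$, then $\dim(V\cap U)=\dim U-1\le R\dim U$. So (2) holds exactly for the nonzero subspaces of $V$, and
$$d^*=d_{\rm free}.$$

Let $k=1$. Then (2) says that $V\subset U\ne K^n$. Take a basis of $U$ consisting of vectors of weight at most $d^*$, and extend it by unit vectors to $n-1$ independent vectors. Their maximal minors form a nonzero vector orthogonal to $V$. Its weight is at most the product of the weights of these vectors, so
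$$d^\perp\le(d^*)^{n-1}.$$

**Both distances must grow.** This holds at every rate. Consider a BSC with crossover probability $0<q<q_0$, where $q_0<1/2$ solves $h(q_0)=1-R$.

Suppose that $V$ has a nonzero word of weight at most $d$. Then $L-O(1)$ of its shifts lie in $V_L$, and their first nonzero positions are distinct. Consider one such position, and tell the decoder the transmitted word up to addition of the corresponding shift. The decoder still errs when all bits in the support of the shift are flipped. Hence $\liminf_L P_b\ge q^d/n$.

Suppose instead that $d^\perp\le d$, and use a dual word of weight at most $d$ as the first row of $M$. The first component of $S_0^B$ is then a sum of at most $d$ noise bits. By (7), $\Phi(V)\le s-\gamma$, where
$$\gamma=1-h\Big(\frac{1-(1-2q_0)^d}{2}\Big)>0 .$$
Choose $q<q_0$ with $nh(q)\ge s-\gamma/2$. By Lemma 1 and the equality in (20), $\lim_L H(X|Y)/L\ge\gamma/2$. Since $H(X|Y)\le nL\,h(P_b)$, the bit error probability is bounded away from zero, by an amount depending only on $n$, $k$ and $d$.

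Thus a sequence fails to achieve capacity if either distance is bounded along a subsequence.

**Intermediate rates.** In general the growth of $d_{\rm free}$ and $d^\perp$ is not sufficient. Take the direct sum of a $(3,1)$ code and a $(3,2)$ code, each with large free distance and large dual free distance. Its rate is $1/2$, but its second summand cannot be decoded when $C<2/3$. Condition (2) detects this, since $d^*=1$. For $1<k<n-1$ we do not claim that $d^*\to\infty$ is necessary.

**A local formula for every code.** Let $V'\supset V$, and choose $M$ so that its first rows form a parity-check matrix of $V'$. Then (7) and (9) give
$$\Phi(V)\le\dim V'-k+\Phi(V')\le\dim V'-k+\frac{H(S'^B)}{|B|}$$
for every nonempty $B$. By (16), the infimum of the right side over all $V'$ and all $|B|\le N$ is within $3n^2\eta$ of $\Phi(V)$. So the information rate of any convolutional code is determined, to a given accuracy, by noise patterns of bounded size, however large its memory is.

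**Infinite memory.** Let $V$ be spanned by $(1,g)$, where the coefficients of $g\in O$ are not eventually periodic. Then $V$ has no nonzero word of finite weight, so (18) holds for every $\eta$. If $C\ge1/2$, this gives $\Phi(V)=2\theta=H(E_0)$. By (8), the syndrome determines $E_0$ almost surely. Feeding this decision back, it determines $E_1$, and so on. Every such code therefore allows exact recovery from the infinite received sequence, even when $C=1/2$.

## V. Explicit Codes and Block Error Probability

At rate $1/2$, explicit examples are classical. If the exponents of a polynomial $g$ with $T$ terms have distinct differences, the self-orthogonal code generated by $(1,g)$ has free distance $T+1$ [18]. These codes were designed for threshold decoding. By Theorem 2 they achieve capacity under MAP decoding as $T\to\infty$. A similar construction works at every rate.

**Theorem 3 (Explicit codes).** *Given $0<k<n$ and $T\ge1$, put*
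$$g_a(z)=\sum_{j=0}^{T-1}z^{3^{aT+j}},\qquad 0\le a<ks .$$
*Arrange these polynomials in a $k\times s$ matrix $P$. The code generated by $[\,I_k\mid P\,]$ satisfies*
$$k!\,(d^*)^{s}\ge T+1 .$$
*Hence these codes achieve capacity as $T\to\infty$.*

The proof is in the Appendix.

**Remarks:**

1. For a fixed code on a noisy BSC, the block error probability tends to one as $L\to\infty$. It can be made to vanish by choosing $L$ together with the code. Decode each bit by MAP and then move to the nearest word of $V_L$. This fails only if at least $d_{\rm free}/2$ bits were wrong. By Markov's inequality and (4), the maximum-likelihood block error probability is at most
$$\frac{nL\,\varepsilon}{(C-R)\,d_{\rm free}} . \tag{21}$$

2. Suppose that $k=n-1$, that $\nu\to\infty$, and that $d_{\rm free}\ge\beta\nu$ for a fixed $\beta>0$. Take $L=\lceil\nu/\sqrt\varepsilon\,\rceil$. By (1) the rate of $V_L$ is at least $R-\sqrt\varepsilon$, and (21) is $O(\sqrt\varepsilon)$. These terminated codes achieve capacity with vanishing *block* error probability.

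3. The largest free distance of a time-invariant $(2,1)$ code grows linearly with its memory [7], [19]. Remark 2 therefore applies to every sequence of rate-$1/2$ codes of maximal free distance and growing memory.

## VI. A Dual Relationship with Trellis Source Coding

A convolutional code can also serve as a quantizer. The encoder finds the nearest codeword by the Viterbi algorithm, and the decoder is a shift register. Random time-varying trellis codes achieve the rate-distortion function [20]. In channel coding we read (19) as saying that the syndrome retains almost all the entropy of the noise. We now read it as saying that the syndrome is almost white.

Let the source consist of $nL$ independent fair bits, with Hamming distortion. The least distortion at rate $R$ is the number $D<1/2$ with $h(D)=1-R$.

**Theorem 4 (Rate-distortion optimality).** *Under the assumptions of Theorem 1, nearest-codeword quantization by $V_L$ has expected distortion per bit at most*
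$$D+\sqrt{\varepsilon+\nu/L}\, .$$

*Proof.* Send a uniform word $X\in V_L$ through a BSC with crossover probability $D$, whose capacity is $R$. By (1) and (3),
$$H(Y)=nL\,h(D)+\dim V_L-H(X|Y)\ge nL(1-\varepsilon)-s\nu .$$
Following Marton [21], couple $Y$ to the source one bit at a time. At each step, use a maximal coupling between a fair bit and the conditional law of the next bit of $Y$ given its past. The fair bits so produced are independent. By Pinsker's inequality, concavity and the chain rule, the expected fraction of disagreements is at most
$$\sqrt{1-H(Y)/(nL)}\le\sqrt{\varepsilon+\nu/L}.$$
The expected relative distance between $Y$ and the codeword $X$ is $D$. The triangle inequality completes the proof. ∎

The rate of $V_L$ is at most $R$, since $V$ projects injectively onto some $k$ coordinates. Hence every sequence with $d^*\to\infty$ achieves the rate-distortion function of the binary symmetric source. This includes the codes of Theorem 3, and all $(2,1)$ codes of growing free distance.

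## VII. Summary

We expressed the information rate of a convolutional code through the innovation entropy of its syndrome, and bounded this entropy using only Hamming weights. At rates $(n-1)/n$ and $1/n$ this determines exactly which sequences of codes achieve capacity. At every rational rate it gives explicit time-invariant codes that are asymptotically optimal for all BMS channels and for the binary symmetric source.

Two properties of the setting carry the proof:

- Time invariance makes the prediction problem the same at all times, so disturbances found at different times can be moved onto one syndrome digit.
- Linearity makes these disturbances add, and limits the number of times at which a small noise pattern can produce an innovation.

The rate $(\ln d^*)^{-1/5}$ is too slow to give useful numbers for practical codes, and we do not expect it to be sharp. The true worst-case gap to capacity at a given free distance remains to be found.

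## Appendix: Proof of Theorem 3

For a set $A\subset\{0,\dots,ks-1\}$ write $g_A=\prod_{a\in A}g_a$. This polynomial has $T^{|A|}$ terms. In base three, each of its exponents has one digit $1$ in the block of positions $[aT,(a+1)T)$ for each $a\in A$, and zeros elsewhere.

We first show that a relation
$$\sum_Ac_Ag_A=0, \tag{22}$$
with Laurent polynomials $c_A$ not all zero, requires the $c_A$ to have total weight at least $T+1$.

Regard (22) as a sum of shifted copies $z^bg_A$, one for each term of each $c_A$. Pick a copy with $|A|$ maximal. Necessarily $A\neq\emptyset$. Any other copy $z^{b'}g_{A'}$ shares at most $T^{|A|-1}$ terms with it, for the following reasons.

- If $|A'|<|A|$, the other copy has at most that many terms.
- If $|A'|=|A|$ and $b'=b$, then $A'\ne A$ and no terms are shared.
- If $|A'|=|A|$ and $b'\ne b$, a shared term comes from exponents $x$ of $g_A$ and $x'$ of $g_{A'}$ with $x-x'=b'-b$. The digitwise difference is the unique expansion of $b'-b$ in base three with digits $0,\pm1$. It is nonzero and its digits sum to zero, so it contains a digit $+1$. This fixes the digit $1$ of $x$ in one of its blocks.

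All $T^{|A|}$ terms of the chosen copy must cancel. So there are at least $T$ other copies, as claimed.

Now let $U$ satisfy (2) and have a basis of $u$ vectors of weight at most $d^*$. We have
$$\dim(V\cap U)>Ru\ge\max\{0,u-s\}.$$
If $u\le s$, extend the basis by unit vectors to $s$ independent vectors. If $u>s$, keep any $s$ of its vectors. In both cases we obtain an $s\times n$ matrix $W$ of rank $s$, whose rows have weight at most $d^*$ and whose row space meets $V$ nontrivially. The $n\times n$ matrix formed by $[\,I_k\mid P\,]$ and $W$ is therefore singular.

Expand its determinant along the first $k$ rows. Each maximal minor of $[\,I_k\mid P\,]$ is a minor of $P$, possibly the empty one. It is thus a nonempty sum of at most $k!$ products $g_A$, and different minors involve different sets $A$. We obtain a relation (22) whose coefficients are the maximal minors of $W$, each used at least once and at most $k!$ times. These minors are not all zero, and their total weight is at most $(d^*)^s$. Hence $k!\,(d^*)^s\ge T+1$. ∎
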